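\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openproblem}{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\val}{val}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}

\title{Graph Colouring with Many Colours is Hard on Average\\
for Cutting Planes and Branch-and-Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

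\begin{document}
\maketitle

\begin{abstract}
We study the standard $0/1$ integer program for $k$-colouring a random graph
with $n$ vertices and average degree $d$. For every $d\le n^{1/4}$ and every
$k$ above a fixed power of $\log n$, we prove that cutting planes needs length
$2^{k^{\Omega(1)}}$ to refute this program. The bound allows arbitrary
coefficients. It also holds for semantic cutting planes and for stabbing
planes, which models branch-and-cut with general disjunctions. In particular,
polynomial-size proofs in these systems certify only a polylogarithmic lower
bound on the chromatic number of graphs that need about $n^{1/4}$ colours. The
argument uses nothing about the graph except local sparsity. Hence it also
gives lower bounds $2^{n^{\Omega(1)}}$ for explicit Ramanujan graphs, on which
sums-of-squares succeeds in degree two. In place of interpolation between two
parties, we divide the vertices at random among polynomially many parties and
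combine the spread lemma with a leave-one-out argument.
\end{abstract}

\section{Introduction}
\label{sec:intro}

How can one certify that a graph has no legal colouring with $k$ colours? The
usual approach in integer programming is to write the colouring constraints as
linear inequalities over $0/1$ variables, and then to add cuts and to branch
until every remaining linear relaxation is infeasible. The trace of such a
computation is a formal proof. A lower bound on the size of these proofs
therefore applies to every choice of cuts and branching rules at once.

Random graphs are the natural test case. A graph sampled from
$\mathcal{G}(n,d/n)$ with $d$ large typically has chromatic number
$\Theta(d/\log d)$, but the counting argument that shows this supplies no
certificate for an individual sample. In this paper we show that for a wide
range of parameters, cuts and branching cannot efficiently certify anything
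close to the true value.

\subsection{Brief Background}

Beame et al.~\cite{BCMM05} proved exponential resolution lower bounds for
colouring sparse random graphs. Lauria and Nordstr\"om~\cite{LN17} constructed
colouring instances that are hard for polynomial calculus, and Atserias and
Ochremiak~\cite{AO19} obtained worst-case lower bounds for Sherali--Adams,
sums-of-squares and bounded-depth Frege by general reductions. Conneryd et
al.~\cite{CdRNPR23} later proved the polynomial calculus bound for random
graphs.

The instances in~\cite{LN17} have short refutations in \emph{cutting
planes}~\cite{CCT87}, and that paper asks for colouring instances that do not.
As far as we know, no superpolynomial cutting planes lower bound has been
published for colouring random graphs, with any number of colours. The same is
true of \emph{stabbing planes}~\cite{BFIKPPR18}, a stronger system that allows
branching on arbitrary integer linear forms.

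Lower bounds on cutting planes length have come mainly from splitting the
variables between two parties. This is the setting of
interpolation~\cite{Pud97}, of lifting~\cite{GGKS20,LMMPZ22}, and of the lower
bounds for random CNF formulas of logarithmic width~\cite{HP17,FPPR22,Sok24}.
Lower bounds for stabbing planes have been obtained by simulation when the
coefficients are small~\cite{FGIPRTW21}, and by interpolation in
general~\cite{GP24}. The closest result for random graphs that we know of is
the recent cutting planes lower bound of de Rezende et al.~\cite{dREGJR26} for
the binary encoding of the clique problem.

Colouring presents two difficulties. First, if $d$ is much larger than
$k\log k$ and the vertices are divided among a few parties, then some party's
own subgraph is already not $k$-colourable. Second, once $d$ exceeds a large
multiple of $k^2$, the instances are refuted by the Lov\'asz theta function,
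that is, by sums-of-squares in degree two~\cite{Coj05,BKM19}. A lower bound in
this range cannot be based on hardness for semidefinite programming.

\subsection{Our Contributions}

We write $\Col(G,k)$ for the usual system of inequalities saying that $G$ is
$k$-colourable. All our lower bounds count lines or nodes, and place no
restriction on the coefficients.

\begin{theorem}
\label{th:random}
There is a constant $\kappa$ such that for all $d\le n^{1/4}$ and
$(\log n)^{\kappa}\le k\le n$, the following holds with probability $1-o(1)$
for $G\sim\mathcal{G}(n,d/n)$. Every refutation of $\Col(G,k)$ in cutting
planes, semantic cutting planes or stabbing planes has size
$2^{\Omega(k^{1/50})}$.
\end{theorem}

For $d=n^{1/4}$ the chromatic number is $\Theta(n^{1/4}/\log n)$, and the
theta function certifies that it is $\Omega(n^{1/8})$. By
Theorem~\ref{th:random}, branch-and-cut cannot get beyond polylogarithmically
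many colours in polynomial size. For every fixed $\delta>0$ it needs size
$2^{n^{\Omega(1)}}$ to rule out $n^{\delta}$ colours.

Theorem~\ref{th:random} is a special case of a lower bound for all locally
sparse graphs (Theorem~\ref{th:main}). This also yields explicit instances.

\begin{theorem}
\label{th:explicit}
There is an explicit infinite family of Ramanujan graphs $G$ on $n$ vertices,
with integers $k=n^{\Omega(1)}$, such that sums-of-squares refutes the
$k$-colourability of $G$ in degree two, while every semantic cutting planes or
stabbing planes refutation of $\Col(G,k)$ has size $2^{n^{\Omega(1)}}$.
\end{theorem}

The lower bound carries over to independent sets.

\begin{corollary}
\label{cor:stable}
In the setting of Theorem~\ref{th:random}, with probability $1-o(1)$ every
stabbing planes proof that $G$ has no independent set of size
$\lceil n/k\rceil$ has size $2^{\Omega(k^{1/50})}$.
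\end{corollary}

Our proof needs the number of colours to grow with $n$. The case of constant
$k$, and in particular $k=3$, remains open for random graphs.

\subsection{Techniques}

We walk backwards through a refutation and maintain a product distribution on
colourings, not necessarily legal, that violate the current line. The factors
correspond to a random partition of the vertices into polynomially many
\emph{blocks}. Each factor, called a \emph{piece}, fixes the colours of a few
vertices, its \emph{core}, and is spread out on the others. The construction
of pieces is a many-party version of the triangle lemma of Garg et
al.~\cite{GGKS20}. The use of the spread lemma~\cite{ALWZ21} in arguments of
this kind is due to Lovett et al.~\cite{LMMPZ22}. Number-in-hand communication
with many parties has been used for tree-like cutting planes by Beame and
Whitmeyer~\cite{BW25}.

The main obstacle is that a fixed vertex takes its colour away from all its
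neighbours. Together, the cores take far more colours from a block than a
spread distribution is guaranteed to survive. We overcome this in two ways.

The first is to require that cores use colours from sparse random lists, which
are sampled after the pieces have been constructed. The lost colours then look
random to a piece, except at vertices that can lose the same colour to several
different neighbours.

The second deals with these exceptional vertices. They are few compared with
the total size of the cores, but would be too many if they all fell in one
block. To prevent this, we associate with each line a single tuple of pieces,
namely the one that violates it the most. If we leave out a group of blocks,
then the rest of this optimal tuple depends on the group only through its
cores. The optimum thus carries little information about how the group is
subdivided, and the exceptional vertices must be distributed nearly evenly.
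This leave-one-out argument is in the spirit of the cavity method from
statistical physics.

\subsection{Outline of This Paper}

Section~\ref{sec:prelims} defines the proof systems, brings them to a common
form, and collects our tools. Section~\ref{sec:lower} proves the lower bound
for locally sparse graphs. Section~\ref{sec:instances} applies it to random
graphs and Ramanujan graphs, and Section~\ref{sec:conclusion} lists some open
problems.

\section{Preliminaries}
\label{sec:prelims}

Logarithms are to base $2$, and $[k]=\{1,\dots,k\}$. The graph $G=(V,E)$ has
$n$ vertices, and $N(v)$ is the set of neighbours of $v$. A \emph{$q$-random}
subset of a finite set contains each element independently with
probability~$q$.

\subsection{Proof Complexity}

Consider a system of integer linear inequalities that includes the bounds
$0\le x_i\le 1$. A \emph{semantic cutting planes} refutation is a sequence of
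linear inequalities ending in $0\ge1$. Each line belongs to the system or is
implied, over $0/1$ points, by at most two earlier lines. The size of the
refutation is the number of lines. Ordinary cutting planes is the special case
in which lines are derived by addition, multiplication by positive integers,
and division with rounding.

A \emph{stabbing planes} refutation is a binary tree. The two edges leaving an
internal node are labelled $a\cdot x\le b-1$ and $a\cdot x\ge b$, for an
integer vector $a$ and an integer $b$. For every leaf, the system together
with the labels on the path to that leaf must have no real solution. The size
is the number of nodes.

\subsection{The Graph Colouring Problem}

The system $\Col(G,k)$ consists of the bounds $0\le x_{v,c}\le1$ and
\begin{subequations}
\begin{align}
  \textstyle\sum_{c\in[k]}x_{v,c}&\ge 1 && v\in V,\\
  x_{v,c}+x_{v,c'}&\le 1 && v\in V,\ c\ne c'\in[k],\\
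  x_{u,c}+x_{v,c}&\le 1 && uv\in E,\ c\in[k]. \label{eq:edge}
\end{align}
\end{subequations}
We call the elements of $V\times[k]$ \emph{pairs}. A \emph{partial colouring}
$C$ is a set of pairs containing at most one pair $(v,C(v))$ for each vertex
$v$, and $\dom C$ is the set of vertices that it colours. It is \emph{legal}
if no edge is monochromatic. A \emph{colouring} is a partial colouring with
domain $V$, legal or not. Viewed as a $0/1$ vector, a colouring satisfies all
of $\Col(G,k)$ except possibly~\eqref{eq:edge}. A \emph{halfspace} is a set of
colourings of the form $\{x: f(x)>\gamma\}$, where
$f(x)=\sum_{(v,c)\in x}a_{v,c}$ with real $a_{v,c}$ and $\gamma$. The same sum
defines $f$ on partial colourings.

We treat all the proof systems at once by means of the following notion. Every
node of a rooted tree counts as one of its own ancestors.

\begin{definition}
A \emph{nested refutation} is a finite rooted tree in which the children of
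each node are ordered from eldest to youngest. Each node $z$ has
\begin{itemize}
\item a halfspace $H_z=\{x:f_z(x)>\gamma_z\}$, where $f_z=0$ and $\gamma_z=-1$
  at the root;
\item at most one designated edge $e_z\in E$;
\item at most two \emph{successors}, each of which is a child of $z$ or an
  elder sibling of an ancestor of~$z$.
\end{itemize}
Every colouring that lies in $H_y$ for all ancestors $y$ of $z$ must make
$e_z$ monochromatic or lie in $H_{z'}$ for a successor $z'$ of $z$.
\end{definition}

Note that the successors of $z$ precede $z$ in the post-order traversal of the
tree.

\begin{proposition}
\label{pr:nested}
If $\Col(G,k)$ has a semantic cutting planes or stabbing planes refutation of
size $S$, then there is a nested refutation with at most $S(S+n^2k+1)$ nodes
and depth at most $1+\log S$.
\end{proposition}

\begin{proof}
For semantic cutting planes, give the root one child for each line, in order,
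and let the last line be the successor of the root. The halfspace of a line
consists of the colourings that violate it, and its successors are its
premises. A line of the form~\eqref{eq:edge} has $uv$ as its designated edge.

For stabbing planes we use the standard heavy path decomposition. At each
internal node, call the child with the smaller subtree \emph{light} and the
other child \emph{heavy}, breaking ties arbitrarily. The root and the light
nodes become nodes of the nested refutation. For a light node $z$, let $H_z$
consist of the colourings that satisfy the label on the edge into $z$.

Let $z$ be the root or a light node, and follow heavy children from $z$ down
to a leaf. The light nodes hanging off this path, from top to bottom, become
the first children of $z$. Write every inequality as $L(x)\ge0$ with $L$
affine. Let $L_1,\dots,L_m$ list the inequalities~\eqref{eq:edge} and the
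labels of the edges into heavy nodes on the whole path from the root to the
leaf. A colouring $x$ that lies in the halfspaces of all ancestors of $z$
satisfies all other axioms and all other labels on this path. By Farkas' lemma
there are therefore $\lambda_1,\dots,\lambda_m\ge0$ such that
$\sum_{i\le m}\lambda_iL_i(x)<0$ for every such $x$.

Give $z$ further children $z_1,\dots,z_m$, in this order, with
$H_{z_i}=\{x:\sum_{h\le i}\lambda_hL_h(x)<0\}$. The successor of $z$ is $z_m$,
and for $i>1$ the node $z_{i-1}$ is a successor of $z_i$. A colouring in
$H_{z_i}$ that is not accounted for in this way has $L_i(x)<0$. If $L_i$ comes
from~\eqref{eq:edge}, we designate the corresponding edge for $z_i$. Otherwise
$L_i$ labels the edge into a heavy node, and by integrality $x$ lies in the
halfspace of its light sibling. This light node is an elder sibling of an
ancestor of $z_i$, and we make it a successor of $z_i$. The bounds follow
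because $m\le S+n^2k$ and a path contains at most $\log S$ light nodes.
\end{proof}

Apart from a degree bound, we use only the following property of the graph.

\begin{definition}
The graph $G$ is \emph{$(s,B)$-sparse} if every set $U$ of at most $s$
vertices spans at most $B|U|$ edges, and at most $B|U|$ vertices outside $U$
have two or more neighbours in $U$.
\end{definition}

Call a set of vertices \emph{closed} if every vertex outside it has at most
$2B$ neighbours in it. Intersections of closed sets are closed, so every set
$W$ has a smallest closed superset $\cl(W)$. Closures of this kind are
standard in lower bounds for sparse instances; see for
example~\cite{CdRNPR23}.

\begin{lemma}
\label{lem:closure}
If $G$ is $(s,B)$-sparse and $|W|\le s/2$, then $|\cl(W)|\le2|W|$. Moreover,
any set of at most $s$ vertices can be ordered so that each vertex has at most
$2B$ earlier neighbours.
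\end{lemma}

\begin{proof}
We obtain $\cl(W)$ by repeatedly adding a vertex with more than $2B$
neighbours in the current set. If $W\neq\emptyset$ and this went on for $|W|$
steps, we would have $2|W|$ vertices spanning more than $2B|W|$ edges. For the
ordering, repeatedly remove a vertex of minimum degree and place it last.
\end{proof}

\subsection{Spread Distributions}

A random subset $A$ of a finite set is \emph{$p$-spread} if
$\Pr[T\subseteq A]\le p^{|T|}$ for every set $T$. It is \emph{$p$-spread with
core $C$} if $C\subseteq A$ always holds and $A\setminus C$ is $p$-spread.

\begin{theorem}[Spread lemma~\cite{ALWZ21,FKNP21,PP24}]
\label{th:spread}
There is an absolute constant $K$ with the following property. Let $A$ be a
$p$-spread random set of size at most $n^2$, where $n\ge2$. Let $Y$ contain
each element of the ground set independently with probability at least $q$.
Then the probability that $Y$ contains no set in the support of $A$ is at most
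$2^{1-q/(Kp\log n)}$.
\end{theorem}

The usual statement, which follows for instance from
\cite[Theorem~1.1]{PP24}, is that a $(Kp\log n)$-random set succeeds with
probability at least $1/2$. The form above is obtained by taking the union of
$\lfloor q/(Kp\log n)\rfloor$ independent such sets. We also need the familiar
way of restoring spreadness.

\begin{lemma}
\label{lem:core}
Let $\alpha>1$, and suppose that $\Pr[T\subseteq A]\le\Gamma p^{|T|}$ for all
$T$. Then there is a set $C$ with $\alpha^{|C|}\le\Gamma$ and
$\Pr[C\subseteq A]\ge(\alpha p)^{|C|}$ such that $A$, conditioned on
$C\subseteq A$, is $\alpha p$-spread with core $C$.
\end{lemma}

\begin{proof}
Take an inclusion-maximal set $C$ with
$\Pr[C\subseteq A]\ge(\alpha p)^{|C|}$. One exists because the empty set
qualifies. The hypothesis gives $\alpha^{|C|}\le\Gamma$, and maximality gives
spreadness.
\end{proof}

\section{Lower Bound for Locally Sparse Graphs}
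\label{sec:lower}

Throughout this section $\varepsilon\in(0,1]$ is fixed,
$D=\lceil3/\varepsilon\rceil+1$, and $n$ is sufficiently large. We assume that
\begin{equation}
\label{eq:k}
  (\log n)^{200D}\le k\le n,\qquad B=\lfloor k^{1/50}\rfloor,
\end{equation}
that $G$ has maximum degree at most $\Delta$, where $1\le\Delta\le n$, and
that $G$ is $(s,B)$-sparse for $s=\Delta n^{\varepsilon}k^{1/10}$. Let
$t=2^{\tau}$ be the least power of two that is at least
$\Delta n^{\varepsilon}$, and put
\[
  w=B(B+1),\qquad M=t\bigl((B+2)w+2\bigr).
\]
We will repeatedly use that $\log n=O(B^{1/(4D)})$, that $\tau=O(\log n)$, and
that $M\le2tB^3\le s/4$.

Suppose that there is a nested refutation with at most $2^B$ nodes and depth
at most $B$, and fix one. We derive a contradiction in three steps.
\begin{enumerate}
\item We define a randomized procedure that leads from a node to one of its
  successors, and observe that it must get stuck somewhere.
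\item We show that the vertices where the procedure could run into trouble are
  distributed nearly evenly over the blocks.
\item We deduce that with high probability the procedure never gets stuck.
\end{enumerate}

There are three independent sources of randomness. Every vertex gets a
uniformly random \emph{label} in $\{0,1\}^{\tau}$, independently of the
others, and the \emph{block} $V_j$ is the set of vertices with label $j$. We
let $R$ be a $(1/B)$-random set of pairs and $\Lambda$ a $(B^{12}/k)$-random
set of pairs. We write $R_v$ and $\Lambda_v$ for the corresponding sets of
colours at $v$. All arbitrary choices below are made according to linear
orders fixed in advance.

The labelling is \emph{balanced} if every vertex has at most $D$ neighbours in
every block. This fails with probability at most
$nt(\Delta/t)^D\le n\Delta n^{-\varepsilon(D-1)}\le1/n$. The set $\Lambda$ is
\emph{regular} if $|\Lambda_v|\le2B^{12}$ and $|\Lambda_u\cap\Lambda_v|<B$ for
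all $u\ne v$. These two quantities are binomial with means $B^{12}$ and
$B^{24}/k\le B^{-26}$, so $\Lambda$ is regular with probability $1-o(1)$.

\subsection{Pieces}

For each block $V_j$ and node $z$ we construct a family of distributions on
legal colourings of $G[V_j]$, called the \emph{pieces of $V_j$ at $z$}. They
depend on the set $V_j$, but not on the other blocks or on $R$ or $\Lambda$. A
piece $\nu$ at depth $i$ is $p_i$-spread with a specified core $\core(\nu)$,
where
\[
  p_i=(2/k)(1+1/B)^i\le6/k .
\]
The \emph{value} $\val(\nu)$ of a piece at $z$ is the minimum of $f_z$ on its
support.

If $G[V_j]$ has a vertex of degree more than $D$, then there are no pieces.
Otherwise there is one piece at the root, with empty core. It colours the
vertices in order, each uniformly among the colours not used by earlier
neighbours. This distribution is $(2/k)$-spread.

Now let $\nu$ be a piece at a node of depth $i$ with children
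$z_1,\dots,z_m$, and let $\cX_0$ be the support of $\nu$. For $h=1,\dots,m$ we
do the following. For each partial colouring $C\supseteq\core(\nu)$ with
$|C\setminus\core(\nu)|\le w$, consider the distributions supported in
$\cX_{h-1}$ that are $p_{i+1}$-spread with core $C$. If there are any, choose
one for which the minimum of $f_{z_h}$ on the support is largest, and declare
it a piece at $z_h$ \emph{derived from} $\nu$. Say that such a piece $\nu'$
\emph{dominates} $x$ if
\[
  \core(\nu')\subseteq x\qquad\text{and}\qquad\val(\nu')\ge f_{z_h}(x).
\]
Let $\cX_h$ consist of those $x\in\cX_{h-1}$ that are dominated by a piece at
$z_h$ derived from $\nu$. The colourings in the final set $\cX_m$ are
\emph{clean} for $\nu$.

A piece at a given node is determined by its own core and the cores of the
pieces from which it descends. Hence a block has at most $(nk+1)^{Bw}$ pieces
at each node, and all cores have size at most $Bw$.

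\begin{lemma}
\label{lem:pieces}
Let $\nu$ be a piece at $z$.
\begin{enumerate}
\item[(a)] A sample from $\nu$ is clean with probability at least $1/2$.
\item[(b)] Let $z'$ be a successor of $z$ with parent $y$, and let $\nu_y$ be
  the piece at $y$ from which $\nu$ descends, with $\nu_y=\nu$ if $y=z$. Then
  every colouring that is clean for $\nu$ is dominated by a piece at $z'$
  derived from $\nu_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $\cX_{h-1}\setminus\cX_h$ has probability at least
$(1+1/B)^{-w}$. Condition $\nu$ on this set, remove $\core(\nu)$ from the
sample, and apply Lemma~\ref{lem:core} with $\alpha=1+1/B$ and
$\Gamma=\alpha^w$. We obtain a distribution supported in
$\cX_{h-1}\setminus\cX_h$ that is $p_{i+1}$-spread with a core
$C\supseteq\core(\nu)$, where $|C\setminus\core(\nu)|\le w$. Let $x$ minimize
$f_{z_h}$ on its support. The piece chosen for $C$ dominates $x$, which
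contradicts $x\notin\cX_h$. So each of the at most $2^B$ children removes
probability less than $(1+1/B)^{-w}\le2^{-B-1}$.

(b) If $y=z$, this holds by the definition of clean. Otherwise let $z'$ be the
$h$th child of $y$, and let the $h'$th child be the ancestor of $z$, so that
$h<h'$. In the construction for $\nu_y$, the support of $\nu$ is contained in
$\cX_{h'-1}\subseteq\cX_h$.
\end{proof}

\subsection{Admissible Partial Colourings}

A vertex with many coloured neighbours could lose all its colours. We prevent
this by reserving the colours in $\Lambda_v$ for such a vertex $v$.

\begin{definition}
Let $C$ be a partial colouring with $|C|\le M$, and let $U=\cl(\dom C)$. A
\emph{certificate} for $C$ is a family of sets $I_v\subseteq N(v)\cap U$, for
$v\in V$, such that
\begin{enumerate}
\item[(i)] $I_v=N(v)\cap U$ for $v\notin U$, and $|I_v|\le4B+2w+2$ for
  $v\in U$;
\item[(ii)] for every edge $uv$ inside $U$ we have $u\in I_v$ or $v\in I_u$;
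\item[(iii)] if $u\in\dom C$, $v\in N(u)$ and $u\notin I_v$, then
  $C(u)\notin\Lambda_v$.
\end{enumerate}
We call $C$ \emph{admissible} if it is legal, is contained in $R\cup\Lambda$,
and has a certificate.
\end{definition}

For admissible $C$ we always use the first certificate, which is determined by
$C$ and $\Lambda$. A colour $c$ is \emph{permitted} at a vertex
$v\notin\dom C$ if
\begin{itemize}
\item $c\in\Lambda_v$ in case $v\in U$, and $c\in R_v$ in case $v\notin U$;
  and
\item $c\notin\Lambda_u$ and $(u,c)\notin C$ for all $u\in I_v$.
\end{itemize}

\begin{lemma}
\label{lem:admissible}
Let $C$ be admissible.
\begin{enumerate}
\item[(a)] Every subset of $C$ is admissible.
\item[(b)] Let $C'$ be a legal partial colouring that gives permitted colours
  to at most $2w+2$ vertices outside $\dom C$. If $|C\cup C'|\le M$, then
  $C\cup C'$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
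(a) The closure $U'$ of the smaller domain is contained in $U$. Take
$I_v\cap U'$ for $v\in U'$, and $N(v)\cap U'$ for $v\notin U'$.

(b) Let $v\in\dom C'$ and $u\in\dom C$ be adjacent. If $u\in I_v$, then
$C'(v)\ne C(u)$ because $C'(v)$ is permitted. Otherwise $v\in U$ by~(i), so
$C'(v)\in\Lambda_v$, whereas $C(u)\notin\Lambda_v$ by~(iii). Thus $C\cup C'$
is legal, and it is clearly contained in $R\cup\Lambda$.

Let $U'=\cl(\dom(C\cup C'))\supseteq U$, and order $U'\setminus U$ as in
Lemma~\ref{lem:closure}. Put $I'_v=I_v$ for $v\in U$ and $I'_v=N(v)\cap U'$
for $v\notin U'$. For $v\in U'\setminus U$, let $I'_v$ consist of the
neighbours of $v$ in $U\cup\dom C'$ and its earlier neighbours in
$U'\setminus U$. There are at most $2B+(2w+2)+2B$ of these, so (i) and~(ii)
hold.

For~(iii), let $u\in\dom(C\cup C')$ and $v\in N(u)$ with $u\notin I'_v$. By
construction this forces $v\in U$, and so $u\notin I_v$. If $u\in\dom C$, we
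are done by~(iii) for $C$. If $u\in\dom C'$, then $v\in I_u$, by~(i) when
$u\notin U$ and by~(ii) when $u\in U$. Hence $C'(u)\notin\Lambda_v$, since
$C'(u)$ is permitted.
\end{proof}

\subsection{States and the Extension Procedure}

We assign to some of the nodes a \emph{state}, which is a tuple consisting of
one piece of every block at that node. The state of the root is the tuple of
root pieces, provided that they all exist. Suppose that $y$ has state
$(\nu_j)_j$ and that $z$ is a child of $y$. A \emph{candidate} for $z$ is a
tuple $(\nu'_j)_j$ of pieces at $z$, with $\nu'_j$ derived from $\nu_j$, such
that $\bigcup_j\core(\nu'_j)$ is admissible. A candidate is determined by this
union. If there are candidates, then the state of $z$ is the one that
maximizes $\sum_j\val(\nu'_j)$. Ties are broken by a fixed order on the
unions.

For a node $z$ with state $(\nu_j)_j$, the \emph{extension procedure at $z$}
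starts from $C=\bigcup_j\core(\nu_j)$ and visits the blocks in lexicographic
order. At block $V_j$ it does the following.
\begin{enumerate}
\item It picks the first colouring $x_j$ that is clean for $\nu_j$ and gives a
  permitted colour to every vertex in $V_j\setminus\dom C$. If there is none,
  the procedure is \emph{stuck} and stops.
\item For each successor of $z$, it takes the first piece dominating $x_j$
  that Lemma~\ref{lem:pieces}(b) provides, and adds its core to $C$. It also
  adds the pairs of $x_j$ at those endpoints of $e_z$ that lie in $V_j$.
\end{enumerate}
A visit adds at most $2w+2$ new pairs, all taken from $x_j$. So $|C|\le M$
throughout, and $C$ stays admissible by Lemma~\ref{lem:admissible}(b).

\begin{proposition}
\label{pr:stuck}
If the labelling is balanced, then the extension procedure gets stuck at some
node.
\end{proposition}

\begin{proof}
Call a node \emph{live} if it has a state and, for each of its ancestors $y$,
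the values of the pieces in the state of $y$ sum to more than $\gamma_y$. The
root is live. Let $z$ be the first live node in post-order, and suppose that
the procedure at $z$ finishes. Put $x=\bigcup_jx_j$.

The support of a piece is contained in that of the piece from which it is
derived, so $x\in H_y$ for every ancestor $y$ of $z$. If $z$ has a designated
edge, then its endpoints are coloured by the final set $C\subseteq x$, which
is legal. Hence $x\in H_{z'}$ for some successor $z'$.

The parent of $z'$ is an ancestor of $z$ and is therefore live. The pieces at
$z'$ selected by the procedure form a candidate, because the union of their
cores is a subset of $C$. Their values sum to at least
$f_{z'}(x)>\gamma_{z'}$, and the state of $z'$ does at least as well. So $z'$
is live and precedes $z$, a contradiction.
\end{proof}

\subsection{Leaving Out a Group of Blocks}

Fix a node $z$ and a label $j$. We split the random choices into
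\[
  \xi=\bigl(\text{the labelling},\ R\cap(V_j\times[k])\bigr)
  \qquad\text{and}\qquad
  \omega=\bigl(\Lambda,\ R\setminus(V_j\times[k])\bigr).
\]
If $z$ has a state and the procedure at $z$ reaches block $V_j$, let $C$ be
the partial colouring at the start of that visit and let $U=\cl(\dom C)$.
Otherwise let $U=\emptyset$. Given $\xi$, let $\omega'$ be an independent copy
of $\omega$, and define $U'$ from $(\xi,\omega')$ in the same way. Put
\[
  X=U\cup\{v\notin U\cup U' : |N(v)\cap(U\cup U')|\ge2\}.
\]
Since $|U\cup U'|\le4M\le s$, sparsity gives $|X|\le2M+4MB\le tB^5$. We show
that $V_j$ receives not much more than its share of $X$.

\begin{lemma}
\label{lem:load}
$\Ex\bigl[\exp(|X\cap V_j|/2B)\bigr]\le\exp(B^5)$.
\end{lemma}

\begin{proof}
Generate $\omega'$ from independent copies $\Lambda'$ and $R'$ of $\Lambda$
and $R$. The second run then uses $R$ on $V_j\times[k]$ and $R'$ elsewhere.
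Fix all of $R,R',\Lambda,\Lambda'$, so that $X$ is a function of the uniformly
random labelling. For $0\le i\le\tau$, let the \emph{$i$th group} consist of
the $t_i=2^{\tau-i}$ blocks whose labels agree with $j$ in the first $i$ bits,
and let $W_i$ be their union. Thus $W_0=V$ and $W_\tau=V_j$.

We claim that once the set $W_i$ and the labels outside it are fixed, $X$
takes at most $\exp(t_iB^5)$ values. Consider either of the two runs, and a
labelling for which it reaches block $V_j$. The \emph{report} of a block lists
the cores of its pieces in the states of all ancestors of $z$. If the block
precedes $V_j$, the report also lists the pairs added during the visit to it.
A report can be written down with $O(B^3\log n)$ bits. So it suffices to show
that two such labellings lead to the same set $C$ if all blocks in the $i$th
group have the same reports. Observe that under the two labellings the run
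uses the same set $\Lambda$, and the same set $R$ outside $W_i\times[k]$. The
blocks outside the group, and their pieces, are also the same.

We first show, by induction from the root to $z$, that the blocks outside the
group have the same pieces in the states. Suppose that this holds at the
parent of a node $y$. Let $C_1$ and $C_2$ be the unions of the cores in the
two states of $y$. They agree on $W_i$, since the reports agree. Combine the
pieces of the first state inside the group with the pieces of the second state
outside it. The union of their cores is $C_2$, and it is admissible under the
first labelling. Indeed, containment in $R\cup\Lambda$ is inherited from $C_1$
on $W_i$ and from $C_2$ elsewhere, and the other conditions involve neither
$R$ nor the labels. So $C_2$ gives a candidate under the first labelling, and
symmetrically $C_1$ gives one under the second. By optimality, the values
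outside the group have the same sum in both states. Then $C_1$ and $C_2$ are
both optimal under both labellings, and the tie-breaking rule gives $C_1=C_2$.

The procedure therefore starts from the same partial colouring in both cases.
At a block in the group, it adds the pairs listed in the report. At any other
block, what it does is determined by the current partial colouring, the pieces
of that block, $\Lambda$, and the part of $R$ on that block. This proves the
claim.

Let $n_i=|X\cap W_i|/t_i$, so that $n_0\le B^5$, and let $m\ge0$. Given $W_i$
and the labels outside it, $W_{i+1}$ is a $(1/2)$-random subset of $W_i$. For
a fixed set of $\ell\geq 1$ vertices in $W_i$ and $r\ge0$, Hoeffding's
inequality bounds the probability that more than $(1+1/\tau)\ell/2+r$ of them
lie in $W_{i+1}$ by
\[
  \exp\bigl(-2(\ell/2\tau+r)^2/\ell\bigr)\le\exp(-4r/\tau).
\]
Take $r=\tau t_{i+1}(B^5+m)$ and a union bound over the possible values of
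$X$. Except with probability $e^{-m}$, we get
\[
  n_{i+1}\le(1+1/\tau)\,n_i+\tau(B^5+m).
\]
Hence, except with probability $\tau e^{-m}$,
\[
  |X\cap V_j|=n_\tau\le e(1+\tau^2)(B^5+m)\le B(B^5+m).
\]
Integrating this tail bound gives
$\Ex[\exp(|X\cap V_j|/2B)]\le(1+\tau)\exp(B^5/2)\le\exp(B^5)$.
\end{proof}

Call $\xi$ \emph{good} if the labelling is balanced and
$\Ex[\exp(|X\cap V_j|/2B)\mid\xi]\le\exp(2B^5)$. By Lemma~\ref{lem:load} and
Markov's inequality,
\begin{equation}
\label{eq:markov}
  \Pr[\text{the labelling is balanced but $\xi$ is not good}]\le e^{-B^5},
  \qquad
  \Pr\bigl[|U\cap V_j|>4B^6\bigr]\le e^{-B^5}.
\end{equation}

\subsection{The Procedure Does Not Get Stuck}

We keep $z$ and $j$ fixed. Given $\xi$, call $\omega$ \emph{relevant} if
$\Lambda$ is regular and the procedure at $z$ reaches block $V_j$. For
relevant $\omega$ define
\begin{align*}
  P(\omega)&=\bigl(\Lambda\cap(U\times[k])\bigr)\cup
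             \bigl(C\setminus(V_j\times[k])\bigr),\\
  F(\omega)&=\{(v,c): v\in V_j\setminus U\text{ and }(u,c)\in P(\omega)
             \text{ for some }u\in N(v)\}.
\end{align*}
The pairs in $F(\omega)$ are those that are lost to the vertices of
$V_j\setminus U$. Put $q=B^{13}/k$, and let $Y$ be a $q$-random subset of
$V_j\times[k]$. This set is used only in the analysis. Typically $Y$ may well
meet $F(\omega)$, but the next lemma shows that it is unlikely to do so for
all $\omega$ in a fixed event that is not extremely rare.

\begin{lemma}
\label{lem:avoid}
Let $\xi$ be good, and let $\cE$ be a set of relevant outcomes with
$\Pr[\omega\in\cE\mid\xi]\ge2^{-B^{20}}$. Then with probability $1-o(1)$ over
$Y$, there is an $\omega\in\cE$ with $F(\omega)\cap Y=\emptyset$.
\end{lemma}

\begin{proof}
The set $P(\omega)$ is contained in
$\Lambda\cup(R\setminus(V_j\times[k]))$. Given $\xi$, the latter contains each
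pair independently with probability at most $2/B$. Conditioned on $\cE$, we
therefore have $\Pr[T\subseteq P(\omega)]\le2^{B^{20}}(2/B)^{|T|}$ for all
$T$. Lemma~\ref{lem:core} with $\alpha=2$ gives a set $P_0$ of at most
$B^{20}$ pairs and an event $\cE'\subseteq\cE$ such that
\[
  \Pr[\cE'\mid\xi]\ge2^{-B^{20}}(4/B)^{B^{20}}\ge B^{-B^{20}}
\]
and such that $P(\omega)$, conditioned on $\cE'$, is $(4/B)$-spread with core
$P_0$. For the rest of the proof, $\omega$ and $\omega'$ are independent
samples conditioned on $\xi$ and $\cE'$. Since $\xi$ is good,
\begin{equation}
\label{eq:moment}
  \Ex\bigl[\exp(|X\cap V_j|/2B)\bigr]\le B^{2B^{20}}\exp(2B^5)\le\exp(B^{21}).
\end{equation}

Let $J(\omega,\omega')$ be the set of pairs in $F(\omega)$ whose vertex lies
in $X$. A vertex outside $U$ has at most $2B$ neighbours in $U$, and each of
these occurs in at most $2B^{12}+1$ pairs of $P(\omega)$. Hence
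$|J|\le5B^{13}|X\cap V_j|$. Put $\beta=(4/B)^{1/D}\ge1/B$, and call a nonempty
set $T$ of pairs \emph{popular for $\omega$} if
\[
  \Pr_{\omega'}[T\subseteq J(\omega,\omega')]>\beta^{|T|}.
\]

Sample $Y$ by first taking a $2q$-random set $Y^+\subseteq V_j\times[k]$ and
then keeping each element with probability $1/2$. Over $\omega$ and $Y^+$, the
expected number of subsets of $Y^+$ that are popular for $\omega$ is at most
\[
  \sum_{T\ne\emptyset}(2q/\beta)^{|T|}\Pr[T\subseteq J]
  =\Ex\bigl[(1+2q/\beta)^{|J|}\bigr]-1
  \le\Ex\bigl[\exp(\theta\,|X\cap V_j|/2B)\bigr]-1,
\]
where $\theta=20B^{28}/k\le20B^{-22}$. By Jensen's inequality
and~\eqref{eq:moment}, this is at most $e^{20/B}-1=o(1)$. Call $\omega$
\emph{plain} if no subset of $Y^+$ is popular for it. With probability
$1-o(1)$, the set $Y^+$ has the following two properties.
\begin{itemize}
\item $\Pr[\omega\text{ is plain}]\ge1/2$. This follows from Markov's
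  inequality.
\item $Y^+$ contains no pair $(v,c)$ such that $(u,c)\in P_0$ for a neighbour
  $u$ of $v$. There are at most $DB^{20}$ such pairs, and $2qDB^{20}=o(1)$.
\end{itemize}
Fix such a set $Y^+$. We claim that $F(\omega')\cap Y^+$, conditioned on
$\omega'$ being plain, is $8\sqrt{\beta}$-spread.

It suffices to consider a nonempty set $T$ that is contained in
$F(\omega)\cap Y^+$ for some plain $\omega$, and we fix this $\omega$. For
each $(v,c)\in T$, choose a \emph{source} $(u,c)\in P(\omega)$ with
$u\in N(v)$. No source lies in $P_0$. As the labelling is balanced, each
source serves at most $D$ pairs.

Suppose that $T\subseteq F(\omega')$, and let $(v,c)\in T$. Then
$v\notin U\cup U'$. If the source of $(v,c)$ is not in $P(\omega')$, then
$P(\omega')$ contains $(u',c)$ for a different neighbour $u'$ of $v$. In that
case $v$ has two neighbours in $U\cup U'$, and so
$(v,c)\in J(\omega,\omega')$. Consequently there is a set $T'\subseteq T$ with
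$|T'|\ge|T|/2$ such that all sources of $T'$ lie in $P(\omega')$, or else
$T'\subseteq J(\omega,\omega')$. For fixed $T'$, the first event has
probability at most $(4/B)^{|T'|/D}=\beta^{|T'|}$. So does the second, because
$\omega$ is plain. Therefore
\[
  \Pr[T\subseteq F(\omega')\mid\omega'\text{ is plain}]
  \le2\cdot2^{|T|}\cdot2\beta^{|T|/2}\le\bigl(8\sqrt\beta\bigr)^{|T|},
\]
as claimed.

Finally, $Y^+\setminus Y$ is a $(1/2)$-random subset of $Y^+$, and
$\sqrt\beta\log n=o(1)$. By Theorem~\ref{th:spread}, with probability $1-o(1)$
it contains $F(\omega')\cap Y^+$ for some $\omega'\in\cE'$. For this outcome
we have $F(\omega')\cap Y=\emptyset$.
\end{proof}

Next we show that $Y$ usually contains what the procedure is looking for. Let
$\nu$ be a piece of $V_j$ at $z$, let $Z\subseteq V_j\setminus\dom\core(\nu)$,
and let $L\subseteq Z\times[k]$. For a colouring $x$ in the support of $\nu$,
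write $x^{\circ}=x\setminus(\core(\nu)\cup(Z\times[k]))$, and put
\[
  \cF(\nu,Z,L)=\bigl\{x^{\circ}: x\text{ is clean for }\nu,\
  x\cap(Z\times[k])\subseteq L,\ x^{\circ}\subseteq R\bigr\}.
\]
For given $\nu$, $Z$ and $L$, this family is determined by $\xi$. Call it
\emph{rich} if $Y$ contains one of its members with probability at least
$3/4$.

\begin{lemma}
\label{lem:rich}
With probability at least $1-2^{-B^{11}}$, the family
$\cF\bigl(\nu,Z,(\Lambda\cap(Z\times[k]))\setminus L_0\bigr)$ is rich for all
$\nu$, all $Z$ with $|Z|\le4B^6$, and all $L_0\subseteq Z\times[k]$ with
$|L_0|\le B^{10}$.
\end{lemma}

\begin{proof}
Fix the labelling together with $\nu$, $Z$ and $L_0$. A sample from $\nu$
meets $L_0$ with probability at most $6B^{10}/k\le1/4$. By
Lemma~\ref{lem:pieces}(a), it is clean and disjoint from $L_0$ with
probability at least $1/4$. Conditioned on this, it is $(24/k)$-spread with
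the same core.

Consider the random set that agrees with $\Lambda$ on $Z\times[k]$ and with
$R\cap Y$ on the rest of $V_j\times[k]$. It is $(B^{12}/k)$-random. If it
contains $x\setminus\core(\nu)$ for some clean $x$ that is disjoint from
$L_0$, then $Y$ contains a member of the family. By Theorem~\ref{th:spread}
and Markov's inequality, the family fails to be rich with probability at most
$8\cdot2^{-B^{12}/(24K\log n)}\le2^{-2B^{11}}$. There are at most
$(nk+1)^{Bw+4B^6+B^{10}}\le2^{B^{11}}$ choices of $\nu$, $Z$ and $L_0$.
\end{proof}

\begin{lemma}
\label{lem:unstuck}
The probability that the labelling is balanced, $\Lambda$ is regular, and the
procedure at $z$ gets stuck at block $V_j$ is at most $3e^{-B^5}$.
\end{lemma}

\begin{proof}
Suppose that all three things happen. Suppose also that $\xi$ is good, that
$|U\cap V_j|\le4B^6$, and that the conclusion of Lemma~\ref{lem:rich} holds.
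By~\eqref{eq:markov}, these additional assumptions cost probability at most
$2e^{-B^5}+2^{-B^{11}}$.

Let $\nu$ be the piece of $V_j$ in the state of $z$. At the start of the
visit, the part of $C$ on $V_j$ is exactly $\core(\nu)$. Let
$Z=(U\cap V_j)\setminus\dom C$, and let $L$ be the set of pairs $(v,c)$ with
$v\in Z$ and $c$ permitted at $v$. By regularity, each $u\in I_v$ excludes at
most $B$ colours from $\Lambda_v$. So $L$ is obtained from
$\Lambda\cap(Z\times[k])$ by removing at most $4B^6(4B+2w+2)B\le B^{10}$
pairs. Thus $\cF(\nu,Z,L)$ is rich. Note also that $|L|\le8B^{18}$.

Suppose that a member $x^{\circ}$ of this family were disjoint from
$F(\omega)$. Then $x$ would give permitted colours to the vertices of $Z$, by
the choice of $L$. It would also give a permitted colour to each
$v\in V_j\setminus U$. Indeed, $x(v)\in R_v$, and avoiding $F(\omega)$ takes
care of all remaining conditions except $(u,x(v))\notin C$ for neighbours
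$u\in V_j$. These hold because $x$ is legal and contains $\core(\nu)$. Since
the procedure is stuck, we conclude that $F(\omega)$ meets every member of
$\cF(\nu,Z,L)$.

Now fix a good $\xi$ and a rich family $\cF(\nu,Z,L)$. Let $\cE$ be the set of
relevant $\omega$ for which $F(\omega)$ meets all its members. With
probability at least $3/4$, the set $Y$ contains a member, and then it meets
$F(\omega)$ for every $\omega\in\cE$. Lemma~\ref{lem:avoid} therefore implies
that $\Pr[\cE\mid\xi]<2^{-B^{20}}$. There are at most
$(nk+1)^{Bw+4B^6+8B^{18}}\le2^{B^{19}}$ choices of $\nu$, $Z$ and $L$ with
$|Z|\le4B^6$ and $|L|\le8B^{18}$. The total probability is thus at most
$2e^{-B^5}+2^{-B^{11}}+2^{B^{19}-B^{20}}\le3e^{-B^5}$.
\end{proof}

The general lower bound now follows.

\begin{theorem}
\label{th:main}
For every $\varepsilon\in(0,1]$ there is a constant $\kappa$ such that the
following holds for all sufficiently large $n$. Let
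$(\log n)^{\kappa}\le k\le n$, $B=\lfloor k^{1/50}\rfloor$ and
$1\le\Delta\le n$. Let $G$ be a $(\Delta n^{\varepsilon}k^{1/10},B)$-sparse
graph with $n$ vertices and maximum degree at most $\Delta$. Then every
semantic cutting planes or stabbing planes refutation of $\Col(G,k)$ has size
greater than $2^{B/3}$.
\end{theorem}

\begin{proof}
Take $\kappa=200D$ as in~\eqref{eq:k}. By Proposition~\ref{pr:nested}, a
refutation of size at most $2^{B/3}$ gives a nested refutation with at most
$2^B$ nodes and depth at most $B$. With probability $1-o(1)$ the labelling is
balanced and $\Lambda$ is regular. Whenever this happens,
Proposition~\ref{pr:stuck} says that the procedure gets stuck at some node and
some block. But by Lemma~\ref{lem:unstuck}, the probability of all this is at
most $2^B\cdot t\cdot3e^{-B^5}=o(1)$, a contradiction.
\end{proof}

\section{Hard Instances from Random Graphs and Ramanujan Graphs}
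\label{sec:instances}

It remains to verify sparsity for the graphs in the introduction.

\begin{proof}[Proof of Theorem~\ref{th:random}]
We apply Theorem~\ref{th:main} with $\varepsilon=1/8$ and $\Delta=2n^{1/4}$.
The degree bound holds with probability $1-o(1)$ by the Chernoff bound, and
$\Delta n^{\varepsilon}k^{1/10}\le\sqrt n$ for large $n$.

Fix a set $U$ of $m\le\sqrt n$ vertices. The number of edges inside $U$ is
binomial with mean at most $m^2d/n\le m$. The number of vertices outside $U$
with at least two neighbours in $U$ is binomial with mean at most
$n(md/n)^2\le m$. Each of these exceeds $Bm$ with probability at most
$(e/B)^{Bm}\le2^{-Bm}$. Since $\sum_{m\ge1}2n^m2^{-Bm}=o(1)$, the graph is
$(\sqrt n,B)$-sparse with probability $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:explicit}]
Let $p\equiv1\pmod4$ be a large prime, and let $r$ be the least prime with
$r\equiv1\pmod{4p^{1000}}$. By Linnik's theorem $r=p^{O(1)}$, and by quadratic
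reciprocity $p$ is a square modulo $r$. For such primes, Lubotzky, Phillips
and Sarnak~\cite{LPS88} construct a $(p+1)$-regular graph $G$ on
$n=r(r^2-1)/2$ vertices. Its girth is at least $2\log_pr>2000$, and all its
eigenvalues other than $p+1$ have absolute value at most $\lambda=2\sqrt p$.
Put $\Delta=p+1$ and $k=\lfloor\sqrt p/2\rfloor$. Choose a constant
$\varepsilon>0$ such that $n^{\varepsilon}\le p$ for all large $p$. Then
$\Delta n^{\varepsilon}k^{1/10}\le p^3$ and $B=\Theta(p^{1/100})$.

Let $U$ be a set of $m\le p^3$ vertices. For each vertex outside $U$ with at
least two neighbours in $U$, join two of these neighbours by an auxiliary
edge. A cycle of length $\ell\ge2$ in the auxiliary multigraph gives a cycle
of length $2\ell$ in $G$. So neither this multigraph nor $G[U]$ has a cycle of
length at most $1000$. By the Moore bound, each has at most
$m^{1+1/500}+m\le(p^{3/500}+1)m\le Bm$ edges. Thus $G$ is $(p^3,B)$-sparse,
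and Theorem~\ref{th:main} gives the lower bound.

The upper bound is Hoffman's argument. Let $A$ be the adjacency matrix and
$x_c=(x_{v,c})_{v\in V}$. The matrix
$Q=A+\lambda I-\frac{\Delta+\lambda}{n}\mathbf{1}\mathbf{1}^{\top}$ is
positive semidefinite. From the equations $x_{v,c}^2=x_{v,c}$,
$\sum_cx_{v,c}=1$, and $x_{u,c}x_{v,c}=0$ for $uv\in E$, we derive in degree
two that
\[
  \sum_cx_c^{\top}Qx_c
  +\frac{\Delta+\lambda}{n}\sum_c\Bigl(\sum_vx_{v,c}-\frac nk\Bigr)^2
  =\lambda n-\frac{(\Delta+\lambda)n}{k}.
\]
The left-hand side is a sum of squares, and the right-hand side is negative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Let $m=\lceil n/k\rceil$. Suppose that the system consisting of
$0\le x_v\le1$, $\sum_vx_v\ge m$, and $x_u+x_v\le1$ for $uv\in E$ has a
stabbing planes refutation of size $S$. To refute $\Col(G,k)$, branch on
$\sum_vx_{v,c}\ge m$ for $c=1,\dots,k$ in turn, and attach a copy of the given
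refutation wherever this inequality holds. On the remaining branch we have
$\sum_{v,c}x_{v,c}\le k(m-1)<n$, which is infeasible. The resulting refutation
has size at most $k(S+1)+1$, so the claim follows from
Theorem~\ref{th:random}.
\end{proof}

\section{Concluding Remarks}
\label{sec:conclusion}

We have shown that local sparsity makes graph colouring hard for cutting
planes and stabbing planes as soon as the number of colours is
polylogarithmic. This remains true when the chromatic number is polynomially
larger, and when a single eigenvalue computation settles the question.

The argument depends on having many colours. A piece may insist that one out
of roughly $k$ given pairs be used, and the random set $R$ misses all of them
with probability at least $2^{-O(k)}$. Our union bound over the nodes of the
refutation therefore cannot reach beyond size $2^{O(k)}$. We see no reason to
believe that the true complexity is limited in this way.

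\begin{openproblem}
Does cutting planes require superpolynomial length to refute the
$3$-colourability of $\mathcal{G}(n,d/n)$ for large constant $d$? Does it
require length $2^{n^{\Omega(1)}}$ when $k$ is polylogarithmic and
$d\le n^{1/4}$?
\end{openproblem}

The restriction $d\le n^{1/4}$ comes from the second condition in the
definition of sparsity, and we have not tried to optimize the exponent. Some
restriction is necessary, since $\mathcal{G}(n,1/2)$ has no independent set of
size $3\log n$, and this fact can be verified by a branching tree of
quasi-polynomial size.

\begin{openproblem}
For fixed $\delta>0$, is there a lower bound $2^{k^{\Omega(1)}}$ as in
Theorem~\ref{th:random} for all $d\le n^{1-\delta}$?
\end{openproblem}

\end{document}
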